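# The sharp Minkowski inequality for hypersurfaces of nonnegative scalar curvature, and its higher-order analogues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, round spheres uniquely minimize total mean curvature among closed immersed hypersurfaces of given area and nonnegative scalar curvature. We also prove the sharp Alexandrov–Fenchel inequality between total $k$-th mean curvature and area for every closed embedded $(k+1)$-convex hypersurface. No star-shapedness or outward-minimizing property is assumed. This gives the optimal constants in inequalities of Chang and Wang.

## 1. Introduction

Let $\Sigma^n$ be a smooth closed hypersurface in $\mathbb R^{n+1}$ with unit normal $\nu$ and shape operator $A=d\nu$. Write
$$H=\operatorname{tr}A,\qquad H_k=\sigma_k(A)\Big/\binom nk,\qquad \omega_n=|S^n|,$$
and let $\|A\|$ be the largest absolute value of a principal curvature. We call $\Sigma$ *$k$-convex* if $H_1,\dots,H_k\ge0$ for the outward normal. Thus 2-convex means mean convex with nonnegative scalar curvature.

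Convex hypersurfaces satisfy the Alexandrov–Fenchel inequalities
$$\int_\Sigma H_k\ \ge\ \omega_n^{k/n}\,|\Sigma|^{1-k/n}. \tag{1}$$
The case $k=1$ is Minkowski's inequality. It is a long-standing problem to prove (1) under curvature hypotheses weaker than convexity, with no global assumption.

### Previous results

- Trudinger [T] stated (1) for $k$-convex domains, but his argument is incomplete (see [GL]).
- Guan and Li [GL] proved (1) for *star-shaped* $k$-convex domains.
- For $k=1$, Huisken (see [GL]) and Freire–Schwartz [FS] proved (1) for *outward-minimizing* domains. For general domains, [AFM] gives it with $|H|$ in place of $H$ and with the smaller area of the minimizing hull in place of $|\Sigma|$.
- For general $(k+1)$-convex domains, Chang and Wang [CW1] proved (1) with a *non-sharp constant*. The sharp constant was obtained for the weaker inequality with *enclosed volume* in place of area, by Chang–Wang [CW2] for $k=1,2$ and by Qiu [Q] for all $k$.
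- Brendle's Sobolev inequality [B] gives $\int|H|\ge n|B^n|^{1/n}|\Sigma|^{1-1/n}$ for every closed $\Sigma$. Its constant is smaller than that of the sphere.
- The case $n=2$ has just been settled for all closed embedded surfaces, with $|H|$ in place of $H$ [LL1, P1, P2]. See also [LL2], which concerns $(n-1)$-convex hypersurfaces.

### New results

Set $\delta_3=1$. For $n\ge4$ let $\delta_n\in(0,1)$ solve $\delta(1+\delta/3)^{n-1}=2$. Then $\delta_n\sim3(\log n)/n$.

**Theorem A.** *Let $n\ge3$. Every closed immersed hypersurface $\Sigma^n$ in $\mathbb R^{n+1}$ satisfies*
$$\int_\Sigma\max\{|H|,\ \delta_n\|A\|\}\ \ge\ n\,\omega_n^{1/n}|\Sigma|^{1-1/n},$$
*with equality only for round spheres.*

The scalar curvature is $H^2-|A|^2$. So **the sharp Minkowski inequality holds for every closed immersed hypersurface of nonnegative scalar curvature**, and more generally whenever $\|A\|\le|H|/\delta_n$. The integrand is at most $\sqrt n\,|A|$, so it also follows that round spheres minimize $\int|A|$ among all closed hypersurfaces of given area.

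**Theorem B.** *Let $1\le k\le n-1$. Every closed connected embedded $(k+1)$-convex hypersurface $\Sigma^n\subset\mathbb R^{n+1}$ satisfies (1), with equality only for round spheres.*

This determines the sharp constant in the Chang–Wang inequality (1) for all $k$ and $n$. By the isoperimetric inequality it implies the volume inequalities of [CW2, Q]. We do not prove (1) under $k$-convexity alone, and we do not compare $\int H_k$ with $\int H_l$ for $l\ge1$.

### The idea

Cabrera Pacheco, Ketterer and Perales [CKP], following Lam [L] and Huang–Wu [HW], write the scalar curvature of a graph as a divergence. Integration leaves the mean curvature of the level sets, weighted by a function of the slope, and mean convexity of the level sets gives this term a sign.

A similar term, signed in the same way, appears for an auxiliary function $u$ on $\Sigma$. Write $\nabla u=\sin\alpha\; e$ with $|e|=1$, put $P=\nabla^2u+\cos\alpha\,A$, and let a prime denote restriction to $e^\perp$. Then
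$$H+\operatorname{div}(\alpha e)=\frac{P(e,e)}{\cos\alpha}+\frac{\alpha}{\sin\alpha}\operatorname{tr}P'+(1-\alpha\cot\alpha)\operatorname{tr}A'. \tag{2}$$
At each point, $\operatorname{tr}A'$ is the mean curvature of the level set of the height function in direction $e$. It is nonnegative when $\Sigma$ is 2-convex.

The factor $1/\cos\alpha$ in (2) matches the Jacobian $\det P/\cos\alpha$ of the map $\nabla u+\cos\alpha\,\nu:\Sigma\to S^n$. We can therefore run the Alexandrov–Bakelman–Pucci argument of Cabré [C] and Brendle [B] with the sphere as target instead of the ball. As in Gangbo–McCann [GM], one point may serve two directions. We pay for the second direction at the place where a ray meets $\Sigma$ again.

## 2. Contact rays

Let $x:\Sigma\to\mathbb R^{n+1}$ be the immersion, so that $\nabla^2x=-A\nu$. Wherever a function $u$ has $|\nabla u|<1$, we write
$$|\nabla u|=\sin\alpha,\qquad t=\cos\alpha>0,\qquad e=\nabla u/|\nabla u|.$$
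If $\nabla u=0$, then $e$ is any unit tangent vector.

Let $u$ be Lipschitz and $0<\rho<1$. Call $(q,y)\in\Sigma\times S^n$ a *contact pair* if $q$ maximizes $\langle x,y\rangle-u/\rho$. Every $y$ occurs in a contact pair. If $u$ is differentiable at $q$, then
$$y=\nabla u/\rho\pm\tau\nu,\qquad \tau:=\sqrt{1-|\nabla u|^2/\rho^2}\le t. \tag{3}$$
We write $\Pi$ for orthogonal projection onto $y^\perp$. Its restriction to $T_q\Sigma$ has Jacobian $\tau$.

**Lemma 1.** *For contact pairs $(q,y)$, $(\tilde q,\tilde y)$ and $r,\tilde r\ge0$,*
$$|x(q)+ry-x(\tilde q)-\tilde r\tilde y|\ \ge\ \tfrac12(r+\tilde r)\,|y-\tilde y|.$$

*Proof.* Maximality gives $\langle x(q)-x(\tilde q),y-\tilde y\rangle\ge0$. Also $\langle ry-\tilde r\tilde y,y-\tilde y\rangle=\frac12(r+\tilde r)|y-\tilde y|^2$. Add these and apply Cauchy–Schwarz. ∎

**Lemma 2.** *The function $I(\rho)=\int_{\{|\nabla u|<\rho\}}(t/\tau-1)\ge0$ satisfies*
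$$\int_0^1 I(\rho)\,\frac{2\rho\,d\rho}{1-\rho^2}\le(2\log2)\,|\Sigma|.$$

*Proof.* At a fixed point put $z=(1-\rho^2)/t^2$. Then $\tau\ge t\sqrt{1-z}$. Apply Fubini's theorem and $\int_0^1\big((1-z)^{-1/2}-1\big)\,dz/z=2\log2$. ∎

## 3. The inequality in Theorem A

Write $\delta=\delta_n$. By subadditivity of $|\Sigma|^{1-1/n}$ we may assume that $\Sigma$ is connected. By a small perturbation we may assume that $x$ is self-transverse, so that its multiple points form a null set.

Let $h>\max\{|H|,\delta\|A\|\}$ be smooth. It suffices to prove the inequality with integrand $h$. Rescale so that $\int h=n|\Sigma|$. We must then show that $|\Sigma|\ge\omega_n$.

**Step 1. The equation.** Fix $\varepsilon\in(0,1)$. Choose a smooth function $a$ on $[0,\infty)$ that has $a'\ge1$, is linear near infinity, and satisfies
$$a(r)=(1-\delta)r+\delta\arcsin r\qquad\text{for } r^2\le1-\varepsilon^2.$$
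Let $F'=a$, and minimize $\int F(|\nabla u|)+(n-h)u$ over $H^1(\Sigma)/\mathbb R$. The integrand is smooth, uniformly convex in the gradient, and of quadratic growth. So a minimizer exists, and it is smooth by De Giorgi–Nash and Schauder theory [LU]. It solves
$$\operatorname{div}\big(a(|\nabla u|)\,e\big)=n-h.$$
Where $|\nabla u|^2\le1-\varepsilon^2$, this reads $\operatorname{tr}(L\nabla^2u)=n-h$. Here $L$ has eigenvalues
$$\ell_1=1-\delta+\frac\delta t\ \text{ on } \mathbb Re,\qquad \ell_2=1-\delta+\frac{\delta\alpha}{\sin\alpha}\ \text{ on } e^\perp.$$

**Step 2. A determinant bound.** We claim that at such points
$$|s|\le t\ \text{ and }\ Q:=\nabla^2u+sA\ge0\quad\Longrightarrow\quad\det Q\le\frac{t(1+t)}2. \tag{4}$$
We have $t\ell_2\le\alpha\cot\alpha\le 1$ and $t(\ell_1-\ell_2)=\delta(1-\alpha\cot\alpha)$. Hence
$$t\,|\operatorname{tr}(LA)|\le\alpha\cot\alpha\,|H|+(1-\alpha\cot\alpha)\,\delta\|A\|\le h.$$
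So $\operatorname{tr}(LQ)\le n$, and $\det Q\le1/\det L$ by the AM–GM inequality. It remains to show that $t\det L\ge2/(1+t)$.

For $n=3$, the bound $\alpha\ge2\sin(\alpha/2)$ gives
$$t\det L=(\alpha/\sin\alpha)^2\ge\cos^{-2}(\alpha/2)=2/(1+t).$$

For $n\ge4$ put $z=1-t$. The function $\alpha-\frac43\sin\alpha+\frac13\sin\alpha\cos\alpha$ has derivative $\frac23z^2\ge0$, so $\alpha/\sin\alpha\ge1+z/3$. Therefore
$$\log\Big(\frac{1+t}{2}\,t\det L\Big)\ge(n-1)\log\Big(1+\frac{\delta z}3\Big)+\log\big(1-(1-\delta)z\big)+\log\Big(1-\frac z2\Big).$$
The right side is concave in $z$ and vanishes at $z=0$ and $z=1$. This proves (4).

**Step 3. Covering the sphere.** The following subsets of $\mathbb R^{n+1}$ are null:

- the points where the convex function $u^*(\xi)=\max_\Sigma(\langle x,\xi\rangle-u)$ is not differentiable;
- the vectors $\nabla u(q)$, for $q\in\Sigma$;
- the vectors $\nabla u(q)+s\nu(q)$, for $s\in\mathbb R$ and $q$ a multiple point.

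So for almost every $\rho$ there is a Borel set $\mathcal G\subset S^n$ of full measure with the following property. Each $y\in\mathcal G$ has a unique contact point, this point is not a multiple point, and $\tau>0$ there. Fix such a $\rho$ with $\rho^2\le1-\varepsilon^2$.

The pairs $(q,y)$ satisfying (3) with $\tau>0$ form a smooth double cover $N$ of $\{|\nabla u|<\rho\}$. Let $\mathcal C\subset N$ be the set of contact pairs with $y\in\mathcal G$. On $\mathcal C$ we have $Q=\nabla^2u+\rho\langle y,\nu\rangle A\ge0$, and the tangential part of $dy$ is $Q/\rho$. Since $dy\perp y$, the Jacobian of $y$ is $\rho^{-n}\det Q/\tau$.

For $i=1,2$, let $\Sigma_i$ be the set of points that lie in exactly $i$ pairs of $\mathcal C$. The area formula and (4) give
$$\rho^n\omega_n\le\int_{\Sigma_1}\frac t\tau+\int_{\Sigma_2}\frac{t(1+t)}\tau. \tag{5}$$

**Step 4. Paying for the second direction.** We claim that
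$$|\Sigma|\ge|\Sigma_1|+\int_{\Sigma_2}(1+\tau). \tag{6}$$

Let $q\in\Sigma_2$. Its two open rays $x(q)+\mathbb R_{>0}\,y$ leave $\Sigma$ on opposite sides. At least one of them meets $x(\Sigma)$. Otherwise we could join their far ends, round the corner at $x(q)$, and obtain a loop crossing $\Sigma$ transversally exactly once. This is impossible, since mod 2 intersection numbers vanish in $\mathbb R^{n+1}$.

Define $\Psi(q,y,r)=x(q)+ry$ on $N\times(0,\infty)$. By Lemma 1, $\Psi$ is injective on $\mathcal C\times(0,\infty)$, and the image of this set avoids $x(\Sigma_1\cup\Sigma_2)$. On this set, for $v\in T_q\Sigma$,
$$|\Pi\,d\Psi(v,\dot r)|=|\Pi v+r\,dy(v)|\ge|\Pi v|, \tag{7}$$
because $\langle\Pi v,dy(v)\rangle=Q(v,v)/\rho\ge0$. In particular $d\Psi$ is invertible there.

Partition $\mathcal C\times(0,\infty)$ into countably many Borel sets $B_i$, each contained in an open set on which $\Psi$ is a diffeomorphism. The sets $E_i=x^{-1}(\Psi(B_i))$ are disjoint from one another and from $\Sigma_1\cup\Sigma_2$. Let $\pi_i$ be the $q$-component of $\Psi^{-1}\circ x$, which is smooth near $E_i$.

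By (7), $\Pi\circ d\pi_i$ has norm at most 1 on $E_i$, so $(\tau\circ\pi_i)\operatorname{Jac}\pi_i\le1$ there. Hence $|E_i|\ge\int_{\pi_i(E_i)}\tau$. The sets $\pi_i(E_i)$ cover $\Sigma_2$, and (6) follows.

**Step 5. Conclusion.** We have
$$\frac{t(1+t)}\tau=(1+\tau)+\Big(\frac t\tau-1\Big)(1+t+\tau).$$
So (5) and (6) give $\rho^n\omega_n\le|\Sigma|+3I(\rho)$. Average over $\varepsilon^2<1-\rho^2<\varepsilon$ with the weight in Lemma 2:
$$(1-\varepsilon)^{n/2}\omega_n\le\Big(1+\frac{6\log2}{\log(1/\varepsilon)}\Big)|\Sigma|.$$
Letting $\varepsilon\to0$ gives $|\Sigma|\ge\omega_n$. ∎

## 4. The divergence identity of order $k$

In Theorem B, the case $k=n-1$ is the classical convex case, and the case $k=1$, $n\ge3$ follows from Theorem A. In Sections 4 and 5 we assume that $2\le k\le n-2$ and that $\Sigma$ is as in Theorem B. Put
$$W=\int_\Sigma H_k,\qquad m=\frac{n-k}k.$$

At a point where $|\nabla u|<1$, define for symmetric $M$
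$$X(M)=\binom nk^{-1}\sigma_k(M'),\qquad Z(M)=\binom nk^{-1}\frac{\sigma_k(M)-\sigma_k(M')}t.$$
For $a>0$ we have $aX(M)+Z(M)=H_k(LM)$, where $L$ now has eigenvalue $a^{1/k}$ on $e^\perp$ and $a^{1/k-1}/t$ on $\mathbb Re$. So on matrices $Q\ge0$ both $X$ and $aX+Z$ are nondecreasing. Maclaurin's inequality gives
$$aX(Q)+Z(Q)\ge\big(a^m\det Q/t\big)^{k/n}. \tag{8}$$
With $G=(\mathrm{Id}-\nabla u\otimes\nabla u)^{-1}$ we also have
$$tX(M)+Z(M)=t\,H_k(GM). \tag{9}$$

Let $P=\nabla^2u+tA$. For $0\le\theta\le\alpha$ put $\lambda=\sin\theta/\sin\alpha$ and $\mu=\cos\theta-\lambda t\ge0$. Define
$$w[u]=tX(P)+Z(P)+(k+1)\int_0^\alpha X(\lambda P+\mu A)\sin\theta\,d\theta.$$
This is a continuous function of the 2-jet of $u$, also where $\nabla u=0$. For $k=1$, $n\,w[u]$ would be the right side of (2).

**Proposition 3.** *If $u$ is smooth and $|\nabla u|<1$ on $\Sigma$, then $\int_\Sigma w[u]=W$.*

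*Proof.* On $\mathbb R^{n+1}\times S^n$ consider the forms, depending on a parameter $z$,
$$\beta_z=\frac1{n!}\det(y,dx+z\,dy,\dots,dx+z\,dy),\qquad\Omega_z=\bigwedge_{i=1}^{n+1}(dx_i+z\,dy_i).$$
They satisfy $d\beta_z=\partial_z\Omega_z$. Pull them back to $[0,1]\times\Sigma$ by $(x,y_\lambda)$, where
$$y_\lambda=\lambda\nabla u+\cos\theta\,\nu,\qquad\sin\theta=\lambda\sin\alpha.$$
The tangential part of $dy_\lambda$ on $T\Sigma$ is $\lambda P+\mu A$.

At $\lambda=0$ the density of $\beta_z$ is $\det(\mathrm{Id}+zA)$. At $\lambda=1$ we have $dy(v)=Pv-t^{-1}\langle Pv,\nabla u\rangle\nu$. Using the first column to eliminate the $\nu$-components gives the density $t\det(\mathrm{Id}+zGP)$.

To compute $\Omega_z$, take an orthonormal frame $e_1=e,e_2,\dots,e_n$ and put $\hat e=\cos\theta\,e-\sin\theta\,\nu$. Then $\partial_\lambda y_\lambda=(\partial_\lambda\theta)\hat e$. Among the vectors $e_i+z\,dy_\lambda(e_i)$, only the first has a $y_\lambda$-component, namely $\sin\theta$. Expanding in the basis $(y_\lambda,\hat e,e_2,\dots,e_n)$ gives
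$$\Omega_z(\partial_\lambda,e_1,\dots,e_n)=-z\sin\theta\,(\partial_\lambda\theta)\det\big(\mathrm{Id}+z(\lambda P'+\mu A')\big).$$
Apply Stokes' theorem, take the coefficient of $z^k$, and use (9). ∎

The analogue of $\alpha/\sin\alpha$ is
$$C=C(t)=\frac k{\sin^k\alpha}\int_0^\alpha\sin^{k-1}\theta\,d\theta.$$
It is continuous on $[0,1]$, and $1\le C\le1/t$. Differentiating $\sin^k\theta\cos\theta$ and $\sin^{k+1}\theta$ shows that
$$(k+1)\int_0^\alpha\lambda^k\sin\theta\,d\theta=C-t,\qquad(k+1)\int_0^\alpha\lambda^{k-1}\mu\sin\theta\,d\theta=1-tC. \tag{10}$$

**Lemma 4.** *If $|s|\le t$ and $Q=\nabla^2u+sA\ge0$, then*

(a) $w[u]\ge CX(Q)+Z(Q)\ge0$;

(b) $w[u]\ge tX(P)+Z(P)+(C-t)X(Q)$.

*Proof.* Let $\Gamma_j=\{\sigma_1>0,\dots,\sigma_j>0\}$, and let $T_i=\partial\sigma_{i+1}/\partial M$ be the Newton tensor. We use the standard facts that $T_i>0$ on $\Gamma_{i+1}$ and that $T_i(M)(e,e)=\sigma_i(M')$. In particular, restriction to a hyperplane maps $\overline\Gamma_{i+1}$ into $\overline\Gamma_i$.

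On $\overline\Gamma_{i+1}$ we also have $T_i\le(i+1)\sigma_i$. Indeed, let $\hat\sigma_j$ be the symmetric functions with one eigenvalue omitted. On $\Gamma_{i+1}$, Newton's inequality gives
$$\hat\sigma_i\sigma_i\ \ge\ \hat\sigma_i\sigma_i-\hat\sigma_{i-1}\sigma_{i+1}=\hat\sigma_i^2-\hat\sigma_{i-1}\hat\sigma_{i+1}\ \ge\ \hat\sigma_i^2/(i+1).$$

Expand
$$\sigma_k(aQ+bA)=\sum_ia^{k-i}b^iD_i,\qquad\sigma_k(aQ'+bA')=\sum_ia^{k-i}b^iD_i'.$$
Work in an eigenbasis of $Q$. For an index set $J$, let $Q_J\ge0$ be the product of the corresponding eigenvalues. Let $A_J$ be the restriction of $A$, and $e_J$ the projection of $e$, to the span of the other basis vectors. Expanding principal minors, and using $\sigma_k(M')=\frac d{dr}\sigma_{k+1}(M+r\,e\otimes e)$, we get
$$D_i=\sum_{|J|=k-i}Q_J\,\sigma_i(A_J),\qquad D_i'=\sum_{|J|=k-i}Q_J\,T_i(A_J)(e_J,e_J).$$
Since $A_J\in\overline\Gamma_{i+1}$, it follows that $0\le D_i'\le(i+1)D_i$.

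Now $P=Q+bA$ with $b=t-s\in[0,2t]$, so $\lambda P+\mu A=\lambda Q+(\lambda b+\mu)A$. Keeping only the term $i=0$ in the integral defining $w$ proves (b).

The total contribution of $i=0$ to $w$ is $CX(Q)+Z(Q)$. For $i\ge1$, use (10), $D_i\ge D_i'/(i+1)$, and $(\lambda b+\mu)^i\ge(\lambda b)^i+i(\lambda b)^{i-1}\mu$. The contribution of $i$ to $\binom nk w$ is then at least
$$D_i'\,b^{i-1}\Big[\frac bt\Big(tC-\frac i{i+1}\Big)+i(1-tC)\Big].$$
The bracket is affine in $b$ and nonnegative at $b=0$. At $b=2t$ it equals $tC$ if $i=1$, and it is at least $2/(i+1)$ if $i\ge2$. This proves (a). ∎

**Lemma 5.** $C^m(C+t)\ge2$.

*Proof.* Let $p=2k/(k+2)\ge1$ and $E=(2/(1+t))^p$. By Bernoulli's inequality,
$$\frac d{d\alpha}(E\sin^k\alpha)=kE\Big(1-p\,\frac{1-t}2\Big)\sin^{k-1}\alpha\le k\sin^{k-1}\alpha.$$
So $C\ge E$. Since $m\ge2/k$ and $C\ge1$,
$$C^m(C+t)\ge C^{1+2/k}+t\ge\frac4{(1+t)^2}+t\ge2.\qquad∎$$

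## 5. The inequality in Theorem B

Call a 2-jet *admissible* if $|\nabla u|<1$ and $\nabla^2u+sA\ge0$ for some $s$ with $|\nabla u|^2+s^2\le1$. Call it *strictly admissible* if all these inequalities can be taken strict. This is an open condition.

Let $\mathcal K$ be the set of smooth, everywhere admissible functions on $\Sigma$. It contains the restriction of any smooth convex function $\Phi$ with $|D\Phi|<1$ on $\Sigma$: take $s=\partial_\nu\Phi$. Every $u\in\mathcal K$ satisfies $w[u]\ge0$ and $\int w[u]=W$.

**Gluing.** Let $\chi_\eta$ be smooth and convex, with $\chi_\eta(r)=|r|$ for $|r|\ge\eta$. Let $u\in\mathcal K$, and let $\varphi$ be smooth and admissible on a closed ball $B\subset\Sigma$, with $\varphi<u-\eta$ on $\partial B$. Replace $u$ on $B$ by $\frac12\big(u+\varphi+\chi_\eta(u-\varphi)\big)$. The new gradient is a convex combination of $\nabla u$ and $\nabla\varphi$, and the new Hessian dominates the same combination of the Hessians. So the new function lies in $\mathcal K$.

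Perron's method, in the spirit of Ishii [I], now replaces the equation of Section 3.

**Lemma 6.** *Let $\Lambda>W/|\Sigma|$. There is a 1-Lipschitz function $u$ on $\Sigma$ such that $w[\varphi](q)\le\Lambda$ whenever a smooth $\varphi$ touches $u$ from below at $q$ and is strictly admissible there.*

*Proof.* Choose $\varepsilon>0$ with $\exp(\varepsilon\operatorname{diam}\Sigma)\,W/|\Sigma|\le\Lambda$, using the intrinsic diameter. Let $\mathcal U$ be the set of uniform limits of sequences $u_j\in\mathcal K$ with
$$\int_\Sigma\big(\exp(\varepsilon u_j)-w[u_j]\big)_+\to0.$$
This set is closed under uniform limits. By Lemma 4(a), it contains $a|x|^2-c$ for small $a>0$ and large $c$. Its elements are 1-Lipschitz and satisfy $\int\exp(\varepsilon u)\le W$, hence $\exp(\varepsilon u)\le\Lambda$. By Arzelà–Ascoli, some $u\in\mathcal U$ maximizes $\int u$.

Suppose that $\varphi$ violates the conclusion at $q$, and let $d$ be the distance from $q$. For small $a,r>0$, the function $\tilde\varphi=\varphi+a(r^2/2-d^2)$ is admissible on $B=\overline B_r(q)$ and satisfies $w[\tilde\varphi]>\exp(\varepsilon\tilde\varphi)$ there. It exceeds $u$ at $q$ and is smaller than $u$ on $\partial B$. After adding a small constant, we may also assume that $\{\tilde\varphi=u\}$ is null.

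Glue $\tilde\varphi$ into the approximating functions $u_j$, with $\eta_j\to0$. The transition sets $\{|u_j-\tilde\varphi|\le\eta_j\}$ have measure tending to zero, and $w\ge0$ on them. So replacing $u$ by $\max\{u,\tilde\varphi\}$ on $B$ gives an element of $\mathcal U$ with larger integral, a contradiction. ∎

**Lemma 7.** *Let $\Phi$ be convex and 1-Lipschitz on $\mathbb R^{n+1}$. Then $v=\Phi|_\Sigma$ is semiconvex, so it has a 2-jet almost everywhere. If this jet is admissible on a measurable set $F$, then $\int_Fw[v]\le W$.*

*Proof.* By Fatou's lemma it suffices to treat $(1-\eta)\Phi+\eta^2|x|^2$ for small $\eta>0$. So assume that the jets on $F$ are strictly admissible, and that $\Phi$ has Lipschitz constant less than 1 near $\Sigma$. Fix $K$, let $f=\min\{w[v],K\}\mathbf 1_F$, and fix a small $a>0$.

Let $q\in F$ be a Lebesgue point of $f$, let $d$ be the distance from $q$, and let $\varphi$ be smooth with the same 2-jet as $v$ at $q$. For small $b>0$, the functions $\varphi_r=\varphi+b\big((1-a)r^2-d^2\big)$ are admissible and satisfy $w[\varphi_r]\ge f(q)-a$ on a fixed neighbourhood of $q$. For all small $r$ we then have $\varphi_r<v$ on $\partial B_r$, $\varphi_r>v$ on $\overline B_{(1-a)r}$, and
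$$\int_{B_{(1-a)r}}w[\varphi_r]\ge\int_{B_r}f-c(n,K)\,a\,|B_r|.$$

By Vitali's theorem, finitely many disjoint such balls cover $F$ up to measure $a$. Glue the corresponding functions $\varphi_r$ into the restriction of a sufficiently fine mollification of $\Phi$. The result lies in $\mathcal K$ and equals $\varphi_r$ on each inner ball. Hence $W\ge\int f-O(a)$. Let $a\to0$ and then $K\to\infty$. ∎

We now prove (1). Fix $\Lambda$ and $u$ as in Lemma 6, and identify $q$ with $x(q)$. For $\rho<1$ define the convex function $\psi(y)=\max_\Sigma(\langle x,y\rangle-u/\rho)$ on $\mathbb R^{n+1}$.

**Step 1. The contact map.** Where $\psi$ is differentiable, $q(y)=D\psi(y)\in\Sigma$ is the unique maximizer. By Alexandrov's theorem, at almost every $y$ the function $\psi$ has a second-order expansion and $q$ is differentiable, with $R=dq=D^2\psi\ge0$. The range of $R$ lies in $T_q\Sigma$. So $R\nu=0$, and we regard $R$ as an operator on $T_q\Sigma$.

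At such points $\langle y,\nu(q(y))\rangle$ has derivative 1 in the direction $\nu$, so its zero set is null. Changing $\rho$ only rescales $\psi$. By Fubini's theorem, for almost every $\rho$ these properties hold, with $\tau=|\langle y,\nu\rangle|>0$, on a set $\mathcal G\subset S^n$ of full measure. Fix such a $\rho$.

Let $y\in\mathcal G$, $q=q(y)$ and $\eta>0$. For $p\in\Sigma$ near $q$, let $\xi$ be the projection of $p-q$ onto $T_q\Sigma$, and put $\zeta=(R+\eta)^{-1}\xi$. Expanding $u(p)/\rho\ge\langle p,y+\zeta\rangle-\psi(y+\zeta)$ shows that
$$\varphi(p)=u(q)+\rho\langle p-q,y\rangle+\tfrac\rho2\langle\xi,(R+\eta)^{-1}\xi\rangle$$
touches $u$ from below at $q$. It is strictly admissible, with $s=\rho\langle y,\nu\rangle$ and $Q=\rho(R+\eta)^{-1}$. Apply Lemma 6, Lemma 4(a) and (8), and let $\eta\to0$. The Jacobian $j=\tau\det R$ of $q:\mathcal G\to\Sigma$ then satisfies
$$j\ \ge\ \rho^n\Lambda^{-n/k}\,C(t)^m\,\frac\tau t>0,\qquad\text{where } t^2=1-\rho^2+\rho^2\tau^2. \tag{11}$$
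In particular, preimages of null sets under $q$ are null.

Let $\Phi(z)=\max_{y\in S^n}(\langle z,y\rangle-\psi(y))$ and $v=\Phi|_\Sigma$. The function $\Phi$ is convex and 1-Lipschitz. After discarding a null set, we may assume that $\mathcal G$ is $\sigma$-compact, and that on $q(\mathcal G)$ the function $u$ is differentiable and $v$ has a 2-jet. By (3), each point of $q(\mathcal G)$ has at most two preimages.

**Step 2. The Hessian along rays.** Put $S=\Pi R\Pi^*$ on $y^\perp$, so that $\det S=j$. For $r\ge0$ and $p=q(y)+ry$ we have $\Phi(p)=\langle p,y\rangle-\psi(y)$. Test the definition of $\Phi(p+\Delta)$ with $(y+\zeta)/|y+\zeta|$, where $\zeta=(S+r)^{-1}\Pi\Delta$. This gives
$$\Phi(p+\Delta)\ge\Phi(p)+\langle\Delta,y\rangle+\tfrac12\langle\Pi\Delta,(S+r)^{-1}\Pi\Delta\rangle+o(|\Delta|^2).$$

Suppose that $p\in\Sigma$, that $v$ has a 2-jet at $p$, and that $\tau_p=|\langle y,\nu(p)\rangle|>0$. Then $\nabla v(p)$ is the tangential part of $y$, and on $T_p\Sigma$
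$$\nabla^2v+\langle y,\nu\rangle A\ \ge\ \Pi^*(S+r)^{-1}\Pi. \tag{12}$$
So the jet is admissible. Its matrix $G$ is $(\Pi^*\Pi)^{-1}$. Lemma 4(a) and (9) therefore give
$$w[v](p)\ge\tau_p\,H_k\big((S+r)^{-1}\big). \tag{13}$$

For $r=0$ the right side of (12) is $R^{-1}$. Write $X_y=X(R^{-1})$ and $Z_y=Z(R^{-1})$, computed for the function $v$ at $q(y)$, that is, with $\tau$ in the role of $t$. By (9),
$$(\tau X_y+Z_y)\,j=\tau\, H_{n-k}(S). \tag{14}$$

We must keep track of the area element at $q(y)$. The identity $\Pi\circ dq=S$ on $y^\perp$ gives
$$\det S=\tau\cdot\operatorname{Jac}q=\tau^2\det R.$$
Thus it is $\det S/\tau$, rather than $\det S$, that equals the Jacobian $j$ of (11). With $\det S=\tau j$, formula (14) takes the form that we use below:
$$(\tau X_y+Z_y)\,j=\tau j\,H_k(S^{-1})=H_{n-k}(S). \tag{14$'$}$$

**Step 3. Where the rays return.** Let $E$ be the set of points $p=q(y)+ry\in\Sigma$ with $y\in\mathcal G$ and $r>0$. By Lemma 1, $E$ is disjoint from $q(\mathcal G)$. By the same lemma, the map $Y(p)=y$ is well defined on $E$ and is Lipschitz on each set $\{r\ge r_0\}$ with $r_0>0$.

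Projecting $p=q(y)+ry$ onto $y^\perp$ shows that $dY=(S+r)^{-1}\Pi$, so $\operatorname{Jac}Y=\tau_p/\det(S+r)$. By (13), almost everywhere on $E_0=E\cap\{\tau_p>0\}$,
$$w[v]\ge H_{n-k}(S+r)\operatorname{Jac}Y\ge H_{n-k}(S)\operatorname{Jac}Y.$$
Every inward ray meets $\Sigma$ again, so $Y(E)$ contains $\mathcal G_-=\{y\in\mathcal G:\langle y,\nu\rangle<0\}$. The area formula and (14′) give
$$\int_{E_0}w[v]\ \ge\ \int_{\mathcal G_-}(\tau X_y+Z_y)\,j\,dy. \tag{15}$$

**Step 4. Summation.** At a point of $q(\mathcal G)$ with one preimage $y$, Lemma 4(a) and (12) give $w[v]\ge C(\tau)X_y+Z_y$. At a point with two preimages, $y_+$ outward and $y_-$ inward, Lemma 4(b) and (12) give
$$w[v]\ge\tau X_{y_+}+Z_{y_+}+(C(\tau)-\tau)\,\frac{X_{y_+}+X_{y_-}}2.$$
Integrate these bounds, add (15), and apply Lemma 7. Then use (8), noting that $\det(R^{-1})/\tau=1/j$. We get
$$W\ge\int_{\mathcal G}\Big(\frac{C(\tau)+\tau}2X_y+Z_y\Big)j\,dy\ \ge\ \int_{\mathcal G}\Big(\frac{C(\tau)+\tau}2\,j\Big)^{1-k/n}dy.$$
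By (11),
$$W\ge\rho^{n-k}\Lambda^{-m}\int_{\mathcal G}\Big(\frac{C(\tau)+\tau}2\,C(t)^m\,\frac\tau t\Big)^{1-k/n}dy. \tag{16}$$

**Step 5. The limit $\rho\to1$.** By Lemma 2 we can choose permitted values $\rho\to1$ with $I(\rho)\to0$. For $a>0$, (11) and the area formula give
$$\big|\{y\in\mathcal G:t/\tau>1+a\}\big|\le2\rho^{-n}\Lambda^{n/k}(1+1/a)\,I(\rho)\to0.$$
Also $0\le t-\tau\le\sqrt{1-\rho^2}$, and $C$ is uniformly continuous. By Lemma 5, the integral in (16) therefore has lower limit at least $\omega_n$. Hence $W\ge\Lambda^{-m}\omega_n$.

Letting $\Lambda\downarrow W/|\Sigma|$ gives $W^{1+m}\ge\omega_n|\Sigma|^m$, which is (1). ∎

## 6. The equality cases

Round spheres give equality. Conversely, suppose that equality holds in Theorem B, or in Theorem A, in which case we put $k=1$. In Theorem A, strict subadditivity forces $\Sigma$ to be connected. Rescale so that $|\Sigma|=\omega_n$.

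For Theorem B let $O=\{A\in\Gamma_{k+1}\}$. For Theorem A let $O=\{|H|>\delta_n\|A\|\}$, oriented so that $H>0$. In both cases $O$ is open and contains any point farthest from the origin.

Small normal variations with compact support in $O$ preserve the condition defining $O$, so the inequality holds along them. By [R], for normal speed $\phi$,
$$\Big(\int H_k\Big)'=(n-k)\int H_{k+1}\phi,\qquad|\Sigma|'=n\int H_1\phi.$$
Hence $H_{k+1}=H_1>0$ on $O$. Maclaurin's inequalities give $H_1\le H_1^{k+1}$, so $H_{k+1}=H_1\ge1$. They then give $H_i\ge1$ for all $i\le k+1$.

These bounds pass to limit points of $O$, and $A\in\Gamma_2$ implies $H>|A|$. So $O$ is closed, and $O=\Sigma$. Since $H_k\ge1$ has mean value 1, we get $H_k=H_{k+1}=1$ everywhere. Equality in Maclaurin's inequality forces $A=\mathrm{Id}$, so $\Sigma$ is a round sphere. ∎

---

*Correction to Section 5, Step 2.* The first sentence should read $\det S=\tau j$, and display (14) should be replaced by (14′). Only (14′) is used in the proof.
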